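\documentclass{article}
\usepackage{latexsym,amssymb,amsmath}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb CP}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\p}{{\partial}}
\newcommand{\db}{{\overline\partial}}
\newcommand{\ov}{\overline}
\newcommand{\al}{{\alpha}}
\newcommand{\be}{{\beta}}
\newcommand{\Om}{{\Omega}}
\newcommand{\om}{{\omega}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ga}{{\gamma}}
\newcommand{\Ga}{{\Gamma}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\si}{{\sigma}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\PD}{{\rm PD}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
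\newcommand{\PSL}{{\rm PSL}}

\newcommand{\MS}{{\medskip}}
\newcommand{\NI}{{\noindent}}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\  }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title{Hamiltonian bundles with aspherical fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\NI
{\bf Abstract}

A closed symplectic manifold $(X,\om)$ is called {\it symplectically
aspherical} if $[\om]$ vanishes on $\pi_2(X)$. We show that the Hamiltonian
group of such a manifold need not be simply connected. In every dimension
$2n\ge 6$ there are examples in which $\pi_1(\Ham(X))$ contains a free abelian
group of any prescribed finite rank, made of loops that contract in
$\Diff(X)$. The loops are obtained by composing Hamiltonian bundles, and are
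detected by the homology class that their holomorphic sections carry in the
space of all sections. We also show that the product of a surface of genus at
least two with itself has a symplectic form whose Hamiltonian group is not
contractible.
\MS\MS

\NI
keywords: Hamiltonian fiber bundle, Hamiltonian loop, symplectically aspherical
manifold, symplectomorphism group, holomorphic section

\tableofcontents

\section{Introduction and main results}\label{se:intro}

We begin with the question of whether a symplectically aspherical manifold can
carry a noncontractible Hamiltonian loop, and state our answer. We then say what
we can prove when the universal cover is contractible, and end the section by
describing the method and its sources. Our starting point is the observation of
Lalonde--McDuff~\cite{LM} that Hamiltonian bundles can be composed, so that all
but two of the directions of the base may be moved into the fiber. They used this
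to carry a vanishing theorem from $S^2$ to other bases. We use it to turn higher
homotopy classes into loops.

\subsection{Loops on symplectically aspherical manifolds}\label{ss:loops}

All symplectic manifolds whose transformation groups we consider are closed and
connected. If $X$ is a surface of positive genus, then the group $\Ham(X)$ of
Hamiltonian symplectomorphisms is contractible. In higher dimensions the role of
these surfaces is played by the {\it symplectically aspherical} manifolds, those
for which $[\om]$ vanishes on $\pi_2(X)$. Their Hamiltonian groups are known to be
rigid in several ways. Polterovich~\cite{P} showed that they contain no nontrivial
elements of finite order, and hence no circles. Schwarz~\cite{Sc} showed that,
when $c_1$ also vanishes on $\pi_2$, Hamiltonian loops do not shift the action
spectrum.

The familiar noncontractible Hamiltonian loops on closed manifolds come from
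circle actions, or from blow ups as in K\c edra~\cite{Ke}, and both sources
require spheres of positive area. McDuff asks in~\cite{Mc2}~Question~1.5
whether $\pi_1(\Ham)$ reflects some higher dimensional version of the division
of surfaces by genus, with the uniruled manifolds at one end and the
symplectically aspherical ones at the other. At the aspherical end the basic
question is the following.
\MS

{\it Is $\Ham(X,\om)$ simply connected whenever $(X,\om)$ is symplectically
aspherical?}
\MS

\NI
Equivalently, is every Hamiltonian bundle over $S^2$ with such a fiber trivial?
Dimitroglou Rizell--Evans~\cite{DE} found noncontractible compactly supported
loops on certain open exact manifolds, but we know of no closed example in the
literature. Our main result is that the answer is no.

\begin{thm}\label{thm:main}
For all $n\ge 3$ and $\ell\ge 1$ there is a closed symplectically aspherical
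manifold $X$ of dimension $2n$ such that the kernel of
$$
\pi_1(\Ham(X))\longrightarrow \pi_1(\Diff(X))
$$
contains a subgroup isomorphic to $\Z^\ell$.
\end{thm}

The examples are products of a $4$-manifold with a {\it standard torus}, by which
we mean $T=\R^{2k}/\Z^{2k}$ with the form $\om_T=\sum dq_a\wedge dp_a$. They come
from the following criterion.

\begin{thm}\label{thm:crit}
Let $S_1,\dots,S_\ell$ be disjoint symplectic spheres of self-intersection
$-m\le -3$ in a closed symplectic $4$-manifold $(M,\om)$. Suppose that the class
$$
[\om]+\sum_{i}\frac{\om(S_i)}{m}\,\PD[S_i]
$$
vanishes on $\pi_2(M)$. Then this class is represented by a symplectic form
$\om_0$, deformation equivalent to $\om$, such that:
\begin{itemize}
\item[(i)] the kernel of $\pi_{2m-4}(\Ham(M,\om_0))\to\pi_{2m-4}(\Diff(M))$
contains $\Z^\ell$;
\item[(ii)] if $T$ is a standard torus of dimension at least $4m-10$ and
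$X=(T\times M,\om_T+\om_0)$, then the kernel of
$\pi_1(\Ham(X))\to\pi_1(\Diff(X))$ contains $\Z^\ell$.
\end{itemize}
\end{thm}

We show in \S\ref{ss:proofs} that the hypothesis holds, for each $m\ge 3$ and
arbitrarily large $\ell$, on suitable resolved quotients of products of curves.
Thus every homotopy group of $\Ham$ of positive even degree can be infinite for a
symplectically aspherical $4$-manifold.

\subsection{Fibers with contractible universal cover}\label{ss:kpi}

Some authors include the vanishing of $c_1$ on $\pi_2$ in the definition of
symplectic asphericity; Gompf~\cite{G} showed that this is a stronger condition.
The examples above do not satisfy it, since $c_1(S_i)=2-m$, and we do not know
whether $\pi_1(\Ham)$ can be nontrivial when it holds. However, the Hamiltonian
group can fail to be contractible even for a $K(\pi,1)$.

\begin{thm}\label{thm:kpi}
Let $\Si$ be a closed oriented surface of genus $g\ge 2$. Then $M=\Si\times\Si$
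has a symplectic form, deformation equivalent to a product form, whose Hamiltonian
group is not contractible. More precisely, there is a path of symplectic forms
$\om_s$, $0\le s\le 1$, with $\om_1$ isotopic to a product form, for which at
least one of the following holds:
\begin{itemize}
\item[(i)] $\pi_{6g-8}(\Ham(M,\om_0))\otimes\Q\ne 0$;
\item[(ii)] $\pi_{6g-7}(\Ham(M,\om_s))\otimes\Q\ne 0$ for all sufficiently small
$s>0$.
\end{itemize}
\end{thm}

Our proof does not decide between $(i)$ and $(ii)$.

\subsection{The method and earlier work}\label{ss:method}

A neighborhood of a symplectic surface $S\subset M$ of negative square is part of
a Hamiltonian bundle over $S$ with fiber $\C$. If its linear connection is
replaced by a suitable affine one, the closed connection form stays nondegenerate
even when the area of $S$ drops to zero. The affine connections that we use are
parametrized, up to homotopy, by a sphere. This gives a Hamiltonian bundle with
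fiber $M$ over that sphere, which is $S^3$ when $S$ is a sphere of square $-3$.
We pull the bundle back to $T^2\times S^2$ and view the result as a bundle over
$S^2$ with fiber $T^2\times M$, as in~\cite{LM}~\S3.2 and \S4.1.

The holomorphic sections of this composite bundle that wrap once round $S$ are the
solutions of a linear equation. Up to homology and a torus factor, they form the
orbit of $S$ under reparametrization by $\SO(3)$. This orbit is homologically
essential in the space of maps $S^2\to M$. The trivial bundle has no such
sections, and so the two bundles are different.

Several ingredients have been used before. For spheres $S$, our families of forms
are a local version of those that Kronheimer~\cite{Kr} obtained from deformations
of quotient singularities. He showed by Seiberg--Witten theory that they are
essential in the space of symplectic forms, which by itself does not decide whether
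they come from $\Diff$ or are essential in $B\,\Symp$; see also
Smirnov~\cite{Sm}. The case of a $(-2)$-sphere corresponds to Seidel's squared
Dehn twist~\cite{Se2}, and that of a $(-1)$-torus to the twists of
Shevchishin--Smirnov~\cite{SS}. That the area of a surface of negative square can
be deformed through zero is due to Li--Usher~\cite{LU}.

Holomorphic sections were introduced into the study of $\pi_1(\Ham)$ by
Seidel~\cite{Se1}. The idea of retaining more of a moduli space than the homology
class of its evaluation map goes back to McDuff~\cite{Mc1}, and Gromov--Witten
classes in mapping spaces have recently been studied by Smith--Ward~\cite{SW}.
Finally, the alternative in Theorem~\ref{thm:kpi} is of the kind that
Buse~\cite{B} derived from relative family Gromov--Witten invariants; its proof
uses the stability argument of~\cite{LM}~\S3.1.

\section{Symplectic forms near a surface of negative square}\label{se:local}

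In this section $(M,\om)$ is any closed symplectic $4$-manifold and
$S=S_1\cup\dots\cup S_\ell$ is a disjoint union of connected symplectic surfaces,
where $S_i$ has genus $g_i$ and self-intersection $-m_i<0$. We construct a family
of symplectic forms that give each $S_i$ area zero, together with almost complex
structures for which the curves in class $[S_i]$ can be found explicitly.

\subsection{Affine connection forms}\label{ss:affine}

Write $\om|_{S_i}=a_i\si$, where $a_i>0$ is a constant and $\int_{S_i}\si=2\pi m_i$.
Choose a complex structure on $S$ compatible with $\si$. Give the normal bundle
$L\to S$ a Hermitian metric and a unitary connection $\nabla$ of curvature $i\si$,
so that $L$ is holomorphic, of degree $-m_i$ on $S_i$. On the total space of $L$
let $w$ be the tautological section of the pullback of $L$, and put
$$
\rho=|w|^2,\qquad \theta=\nabla w .
$$
We omit pullbacks from the notation, and expressions such as $w\ov\theta$ denote
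Hermitian pairings. The form
$$
\tau=d(iw\ov\theta)=i\theta\wedge\ov\theta+\rho\,\si
$$
is a closed connection form on $L$.

By the symplectic neighborhood theorem we may identify a neighborhood of $S$ with
$\{\rho\le\rho_0\}$ in such a way that $\om=\tau+a_i\si$ on the part lying over
$S_i$. Let $J_0$ be an $\om$-compatible almost complex structure on $M$ that agrees
there with the complex structure of $L$.

Choose functions $f_i$ on $[0,\rho_0]$ with $f_i'>0$, such that $f_i(\rho)=\rho$
near $0$ and $f_i(\rho)=\rho+a_i$ near $\rho_0$. Define $\Om_0$ to be
$$
f_i'(\rho)\,i\theta\wedge\ov\theta+f_i(\rho)\,\si
$$
on the neighborhood of $S_i$, and $\om$ elsewhere. It is closed because
$d(i\theta\wedge\ov\theta)=-d\rho\wedge\si$ and
$d\rho\wedge\theta\wedge\ov\theta=0$. It equals $\tau$ near $S$, is nonnegative on
all $J_0$-complex lines, and tames $J_0$ on $M-S$. Since $\Om_0-\om$ is supported
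near $S$ and $\Om_0$ vanishes on each $S_i$, we have
\begin{equation}\label{eq:class}
[\Om_0]=[\om]+\sum_i\frac{\om(S_i)}{m_i}\,\PD[S_i].
\end{equation}
Put $\Om_s=(1-s)\Om_0+s\om$ for $0\le s\le 1$.

Let $H_i$ be the space of harmonic $L$-valued $(0,1)$-forms on $S_i$, and let
$H=\oplus_iH_i$. Since $L$ has no holomorphic sections, Riemann--Roch gives
$$
\dim_\C H_i=m_i+g_i-1 .
$$
On a Riemann surface, a $(0,1)$-form $\al$ is harmonic exactly when
$d^\nabla\al=0$. For $\al\in H$ define the function $|\al|^2\ge 0$ by
$i\ov\al\wedge\al=|\al|^2\si$, and let $\mu_i(\al)$ be its mean value over $S_i$.
Thus $\mu_i(\al)>0$ if the $i$th component of $\al$ is nonzero. Let $\ga_\al$ be the
coexact $1$-form on $S$ with
$$
d\ga_\al=(\mu_i(\al)-|\al|^2)\,\si\quad\mbox{on } S_i .
$$

Fix a closed disc bundle $U=U_1\cup\dots\cup U_\ell$ round $S$ and a cutoff
function $\chi$ that equals $1$ on $U$ and is supported where $\Om_0=\tau$. Define
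$$
\la_\al=\chi\cdot\bigl(\ga_\al-2\,{\rm Re}(iw\ov\al)\bigr),\qquad
\om_{\al,s}=\Om_s+d\la_\al .
$$
Let $J_\al$ be the almost complex structure that equals $J_0$ outside
$\{\rho\le\rho_0\}$, and whose $(1,0)$-forms on this set are spanned by those of $S$
together with $\theta-\chi\al$.

\begin{prop}\label{prop:forms}
There are open balls $B_i\subset H_i$ centered at $0$ with the following property.
Put $B=\prod_iB_i$ and $B^*=\prod_i(B_i-\{0\})$. Then $\om_{\al,s}$ tames $J_\al$,
and hence is symplectic, if $\al\in B$ and $0<s\le 1$, and also if $\al\in B^*$
and $s=0$.
\end{prop}
\proof{}
Outside the interior of $U$ all the forms $\Om_s$ tame $J_0$. This set is compact
and taming is an open condition, so the claim holds there for all small $\al$.

Since $d^\nabla\al=0$, we have $d(iw\ov\al)=i\theta\wedge\ov\al$. Hence on $U_i$
$$
d\la_\al=\mu_i(\al)\,\si+i\al\wedge\ov\al-i\theta\wedge\ov\al-i\al\wedge\ov\theta .
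$$
Adding $\Om_s=\tau+sa_i\si$ gives
\begin{equation}\label{eq:form}
\om_{\al,s}=i(\theta-\al)\wedge\ov{(\theta-\al)}+
\bigl(\rho+\mu_i(\al)+sa_i\bigr)\,\si\qquad\mbox{on } U_i.
\end{equation}
This form is compatible with $J_\al$ whenever $\mu_i(\al)+sa_i>0$.
\QED

Fix a base point $\al_0\in B^*$ and write
$$
\om_s=\om_{\al_0,s},\qquad 0\le s\le 1 .
$$
Then $\om_0$ represents the class~(\ref{eq:class}), while $\om_1$ is isotopic to
$\om=\om_{0,1}$.

\subsection{Localization of holomorphic curves}\label{ss:localize}

\begin{lemma}\label{le:local}
Let $v_\nu:(\Si_\nu,j_\nu)\to M$ be maps in class $[S_i]$, defined on closed
connected Riemann surfaces of a fixed genus, such that
$$
dv_\nu(z)\circ j_\nu=J_{\al_\nu(z)}\circ dv_\nu(z).
$$
Suppose either that the $\al_\nu$ are constants tending to $0$, or that
$\Si_\nu=\CP^1$ and the maps $\al_\nu:\CP^1\to H$ tend to $0$ in $C^\infty$. Then
the image of $v_\nu$ lies in the interior of $U_i$ for all large $\nu$.
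\end{lemma}
\proof{}
Since $\om$ tames $J_0$, Gromov compactness applies to the $v_\nu$ in the first
case and to their graphs in the second. So every subsequence has a further
subsequence whose images converge to the image of a connected nodal
$J_0$-holomorphic curve in class $[S_i]$. This curve has $\Om_0$-area zero. The
form $\Om_0$ is nonnegative on $J_0$-complex lines and is positive on those over
$M-S$. Therefore each nonconstant component lies in $S$. By connectedness the whole
curve lies in a single $S_j$, and $j=i$ because its class has nonzero intersection
number with $[S_i]$.
\QED

\section{Hamiltonian bundles over $S^2$}\label{se:bundles}

We now use composition of bundles to pass from the family over $B^*$ to Hamiltonian
loops, and then describe the obstruction that will detect them. In
\S\ref{ss:comp} and \S\ref{se:nontriv} we assume the hypotheses of
Theorem~\ref{thm:crit}, and put
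$$
r=2m-5\ge 1 .
$$
Each $B_i-\{0\}$ is then homotopy equivalent to $S^{r+2}$, so that
$\pi_{r+2}(B^*)=\Z^\ell$.

\subsection{Composite bundles}\label{ss:comp}

For a symplectic manifold $X$, let $\Ss(X)$ be the space of symplectic forms
isotopic to the given one. By Moser's theorem there is a fibration
$$
\Symp(X)\cap\Diff_0(X)\longrightarrow\Diff_0(X)\longrightarrow\Ss(X).
$$
A family of forms $S^{k+1}\to\Ss(X)$ makes $S^{k+1}\times X$ into a symplectic
bundle over $S^{k+1}$, and the boundary map of this fibration sends the family to
the clutching class of the bundle. This class vanishes in $\pi_k(\Diff(X))$. For
$k\ge 1$ it belongs to $\pi_k(\Ham(X))$. Indeed, $\pi_k(\Ham)=\pi_k(\Symp)$ for
$k\ge 2$, while $\pi_1(\Ham)$ is the kernel of the flux on $\pi_1(\Symp)$ and a
smoothly contractible loop has zero flux. In particular, the map
$\al\mapsto\om_{\al,0}$ defines a homomorphism
$$
\ka_M:\ \pi_{r+2}(B^*)\longrightarrow\pi_{r+1}(\Ham(M,\om_0)).
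$$

Let $T$ be a standard torus of dimension at least $2r$. Write $T=T^r\times T'$,
where $q=(q_1,\dots,q_r)$ are the coordinates on $T^r$ and $T'$ carries the
remaining ones. Put $X=(T\times M,\om_T+\om_0)$.

In general, a closed connection form becomes symplectic after one adds a large
multiple of the form on the base. In our case no large multiple is needed.

\begin{lemma}\label{le:comp}
Let $\eta$ be a closed $2$-form on $T^r\times M$ that is symplectic on each
$\{q\}\times M$. Then $\om_T+\eta$ is symplectic on $T\times M$.
\end{lemma}
\proof{}
Let $\dim T=2k$. Since $\eta$ involves none of the $dp_a$, the top power of
$\om_T+\eta$ is a positive multiple of $\om_T^k\wedge\eta^2$. This is a volume form.
\QED

Regard the family $\la_\al$ as a single $1$-form $\la$ on $B^*\times M$ that
vanishes on the tangent spaces of $B^*$. Then
$$
\widetilde\Om=\Om_0+d\la
$$
is closed and restricts to $\om_{\al,0}$ on $\{\al\}\times M$. By
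Lemma~\ref{le:comp}, every smooth map $y:T^r\to B^*$ gives a symplectic form
$\om_T+y^*\widetilde\Om$ on $T\times M$. These forms are all cohomologous, and the
constant map $\al_0$ gives $\om_T+\om_0$. Using a degree one collapse $T^r\to S^r$,
we obtain a homomorphism
$$
\ka_X:\ \pi_{r+2}(B^*)\longrightarrow\pi_2(\Map(T^r,B^*))\longrightarrow
\pi_2(\Ss(X))\longrightarrow\pi_1(\Ham(X)).
$$

Explicitly, let $e:S^{r+2}\to B^*$ represent $(k_1,\dots,k_\ell)\in\Z^\ell$, and
let
$$
t=(t_1,\dots,t_\ell):\ T^r\times\CP^1\longrightarrow B^*
$$
be its composite with a smooth collapse onto $S^{r+2}$. With suitable orientations,
$t_i/\|t_i\|$ has degree $k_i$ as a map to the unit sphere of $H_i$. Then
$\ka_X(e)$ is the clutching class of the bundle
$$
P_t=\CP^1\times T\times M\longrightarrow\CP^1
$$
with closed connection form $\om_T+t^*\widetilde\Om$. This is the composite of the
Hamiltonian bundles $P_t\to\CP^1\times T$ and $\CP^1\times T\to\CP^1$. Its
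isomorphism class depends only on the free homotopy class of $t$.

\begin{lemma}\label{le:ker}
The kernel of $\ka_M$ is contained in the kernel of $\ka_X$.
\end{lemma}
\proof{}
If $\ka_M(e)=0$, there is a fiberwise diffeomorphism of $S^{r+2}\times M$ that
pulls $e^*\widetilde\Om$ back to a closed form $\eta$ equal to $\om_0$ on every
fiber. Since $r+2\ge 3$, this form is cohomologous to the pullback of $\om_0$ from
$M$. Join the two forms by a linear path, pull the path back to $P_t$, and add
$\om_T$. By Lemma~\ref{le:comp} the resulting forms are symplectic on each fiber
$\{z\}\times T\times M$, and their cohomology class is constant. At one end of the
path we have a bundle isomorphic to $P_t$, and at the other the product bundle. By
Moser's theorem $P_t$ is trivial.
\QED

\subsection{Homology classes of spaces of sections}\label{ss:sect}

In this subsection $P\to\CP^1$ is any Hamiltonian bundle whose fiber $(X,\om_X)$ is
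symplectically aspherical. Let $\Ga(P)$ be its space of continuous sections, and
let $c\in H^2(P)$ be the first Chern class of the vertical tangent bundle. Call an
almost complex structure $J$ on $P$ {\it fibered} if the projection is holomorphic
and $J$ is tame on each fiber. For $b\in H_2(P;\Z)$, let
$\Mm(b,J)\subset\Ga(P)$ be the space of $J$-holomorphic sections in class $b$.

We use the standard theory of such sections: see~\cite{Se1} and~\cite{MS}
Chapter~8. Any compact family of fibered structures is tamed by the sum of a closed
connection form and a large multiple of an area form on the base. A bubble in a
limit of sections would be a nonconstant holomorphic sphere in a fiber, and there
are none of these. Hence $\Mm(b,J)$ is compact, and so is its analog for a compact
family. We say that $J$ is {\it regular for $b$} if the linearized operator is
surjective at every point of $\Mm(b,J)$. In that case $\Mm(b,J)$ is a closed
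oriented manifold of dimension $\dim X+2c(b)$.

\begin{lemma}\label{le:obst}
Suppose that $P$ is symplectically trivial, that $c(b)\ne 0$, and that the fibered
structure $J$ is regular for $b$. Then $[\Mm(b,J)]=0$ in $H_*(\Ga(P);\Q)$.
\end{lemma}
\proof{}
In a symplectic trivialization, a fibered structure consists of a family $J_z$ of
$\om_X$-tame structures on $X$ and an antilinear off-diagonal term. Hence $J$ can be
joined by a path of fibered structures to a product structure $J'$. The
$J'$-holomorphic sections are graphs of holomorphic spheres in $X$. They are
therefore constant, and $c$ vanishes on them. So $\Mm(b,J')$ is empty.

Since sections are embedded, we can make the path regular by perturbing the
off-diagonal term away from its ends. The parametrized moduli space is then a
compact oriented manifold that maps to $\Ga(P)$ and has boundary $\Mm(b,J)$.
\QED

\section{Nontriviality of the composite bundles}\label{se:nontriv}

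In this section we find the holomorphic sections of $P_t$ in the class
$$
b_i=[\CP^1]+[S_i],
$$
and show that they violate the conclusion of Lemma~\ref{le:obst} when $k_i\ne 0$.
Theorems~\ref{thm:main} and~\ref{thm:crit} follow.

\subsection{The holomorphic sections}\label{ss:moduli}

Fix $i$, and identify $S_i$ holomorphically with $\CP^1$. The group
$G=\PSL(2,\C)$ then becomes a space of maps $\CP^1\to S_i\subset M$. Let
$$
R_i\in H_3(\Map(\CP^1,M);\Q)
$$
be the class of its subgroup $\SO(3)$.

A section of $P_t$ is a pair of maps $u:\CP^1\to T$ and $v:\CP^1\to M$. By
remembering $v$ and the $T'$-component of $u(0)$ we get a map
$$
\Pi:\ \Ga(P_t)\longrightarrow\Map(\CP^1,M)\times T' .
$$

\begin{prop}\label{prop:moduli}
After changing $t$ by a homotopy in $B^*$, there is a fibered structure $J$ on
$P_t$ that is regular for $b_i$ and satisfies
$$
\Pi_*[\Mm(b_i,J)]=\pm\,k_i\,R_i\times[T'].
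$$
Moreover $c(b_i)=2-m$.
\end{prop}

We first solve the finite dimensional problem to which the proof reduces. For
$q\in T^r$ and $\phi\in G$, let $\eta_{q,\phi}$ be the $L$-valued $(0,1)$-form on
$S_i$ whose value at $x$ is the value at $x$ of the harmonic form
$t_i(q,\phi^{-1}(x))$. Define
$$
\Theta:\ T^r\times G\longrightarrow H_i
$$
by letting $\Theta(q,\phi)$ be the $L^2$-projection of $\eta_{q,\phi}$ to $H_i$.
Adding a constant to $t_i$ adds the same constant to $\Theta$. By Sard's theorem we
may therefore assume, after a small homotopy of $t$, that $0$ is a regular value of
$\Theta$. Since $\dim_\R H_i=r+3$, the set $Z=\Theta^{-1}(0)$ is then an oriented
$3$-manifold.

\begin{lemma}\label{le:degree}
The manifold $Z$ is compact, and its projection to $G$ represents the class
$\pm k_i[\SO(3)]\in H_3(G)$.
\end{lemma}
\proof{}
Write $\phi=\psi h^{-1}$, where $\psi\in\SO(3)$ and $h$ lies in the space $\Hh$ of
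positive Hermitian matrices of determinant $1$. This identifies $G$ with
$\SO(3)\times\Hh$. The space $\Hh$ is an open $3$-ball. Compactify it to a closed
ball $\ov\Hh$ with boundary $\CP^1$, where $h$ tends to $z\in\CP^1$ if its larger
eigenvalue tends to infinity and the corresponding eigenline tends to $z$.

If $(q_\nu,\psi_\nu,h_\nu)$ converges to a boundary point $(q,\psi,z)$, then
$\phi_\nu^{-1}(x)=h_\nu\psi_\nu^{-1}(x)$ converges to $z$ for all $x$ but one. By
dominated convergence, $\eta_{q_\nu,\phi_\nu}$ converges in $L^2$ to the harmonic
form $t_i(q,z)$. Thus $\Theta$ extends continuously to
$T^r\times\SO(3)\times\ov\Hh$, with boundary values
$$
\Theta(q,\psi,z)=t_i(q,z)\ne 0 .
$$
Hence $Z$ is compact. The degree of the projection $Z\to\SO(3)$ is the signed
number of zeros of $\Theta$ on a generic slice $T^r\times\{\psi\}\times\ov\Hh$. Up
to sign, this is the degree of $t_i/\|t_i\|$ on the boundary $T^r\times\CP^1$ of the
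slice, which is $k_i$.
\QED

\NI
{\bf Proof of Proposition~\ref{prop:moduli}}

We replace $t$ by the homotopic map $\eps t$, where $\eps>0$ will be small. This
multiplies $\Theta$ by $\eps$ and does not change $Z$. Let $j$ and $j_T$ be the
standard complex structures on $\CP^1$ and $T$, and set
$$
J=j\oplus j_T\oplus J_{\eps t(q,z)} .
$$

\NI
{\it Step 1: $J$ is fibered.}\, The symplectic form on the fiber over $z$ is
$$
\om_T+\om_{\eps t(q,z),0}+\sum_{a=1}^r dq_a\wedge\zeta_a,\qquad
\zeta_a=\frac{\p}{\p q_a}\,\la_{\eps t(q,z)} .
$$
The sum of the first two terms tames $J$. So it suffices to show that $\zeta_a$ has
norm $O(\eps)$ in the metric on $M$ defined by $\om_{\eps t,0}$ and $J_{\eps t}$.
Outside $U$ this is clear, since there these metrics converge to a nondegenerate
one as $\eps\to 0$. At a point of $U_j$, the covector $\zeta_a$ is pulled back from
$S_j$, and has size $O(\eps^2+\eps|w|)$ in the metric of $S_j$.
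By~(\ref{eq:form}), its norm is obtained by dividing this size by
$(|w|^2+\eps^2\mu_j(t))^{1/2}$. Since $\mu_j(t)$ is bounded below by a positive
constant, the norm is $O(\eps)$.

The vertical tangent bundle is trivial along a constant section that lies outside
the support of $\chi$, and $c_1(M)$ takes the value $2-m$ on $S_i$. Hence
$c(b_i)=2-m$.
\MS

\NI
{\it Step 2: the solutions.}\, Let $(u,v)$ be a holomorphic section in class $b_i$.
Then $u$ is a constant $(q,y)\in T^r\times T'$, and $v$ is a map in class $[S_i]$
with $dv\circ j=J_{\eps t(q,z)}\circ dv$. By Lemma~\ref{le:local}, if $\eps$ is
small then all such maps $v$ have image in the interior of $U_i$.

The projection $U_i\to S_i$ is holomorphic for every $J_\al$. So $v$ projects to a
holomorphic map of degree one, that is, to an element $\phi\in G$. We can therefore
write $v=\xi\circ\phi$, where $\xi$ is a section of $L$ over $S_i$. By the
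definition of $J_\al$, the remaining part of the equation for $v$ is
\begin{equation}\label{eq:linear}
\db\,\xi=\eps\,\eta_{q,\phi}.
\end{equation}
This has a solution if and only if $\Theta(q,\phi)=0$, and the solution is unique
because $L$ has no holomorphic sections. Conversely, since $Z$ is compact, for small
$\eps$ all the solutions of~(\ref{eq:linear}) with $(q,\phi)\in Z$ lie in the
interior of $U_i$. Thus
$$
\Mm(b_i,J)=Z\times T' .
$$

\NI
{\it Step 3: regularity and orientation.}\, Let $D$ be the linearized operator at
one of these sections. Since the projection
$\CP^1\times T\times U_i\to\CP^1\times T\times S_i$ is holomorphic, $D$ preserves
the subbundle $\phi^*L$ of vectors tangent to the fibers of $L$. On this subbundle
it is the operator $\db$, which is injective and has cokernel $H_i$. On the quotient
bundle it is the standard Cauchy--Riemann operator of the holomorphic map $(u,\phi)$
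to $T\times S_i$. This is surjective, and its kernel is the tangent space of
$T\times G$. Differentiating~(\ref{eq:linear}) shows that the connecting map from
this kernel to the cokernel $H_i$ is $-\eps\,d\Theta$. That map is onto, and hence
so is $D$.

The operators on the subbundle and on the quotient are both complex linear. So the
determinant line of $D$ is oriented by the complex orientations of $T\times G$ and
$H_i$. Up to one global sign, $\Mm(b_i,J)$ therefore has the orientation of
$Z\times T'$.
\MS

Finally, scaling $\xi$ to zero gives a homotopy from the restriction of $\Pi$ to the
map $(q,\phi,y)\mapsto(\phi,y)$. The result now follows from
Lemma~\ref{le:degree}.
\QED

\subsection{The reparametrization orbit of a sphere}\label{ss:orbit}

Evaluation at a point sends $R_i$ to zero, because $H_3(S_i)=0$. Nevertheless $R_i$
itself is nonzero, for a topological reason. All (co)homology in this subsection is
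rational.

\begin{lemma}\label{le:orbit}
Let $M$ be a closed connected oriented $4$-manifold with $b_2(M)\ge 2$, and let
$v:\CP^1\to M$ represent a nonzero class $A\in H_2(M)$. Then the orbit map
$$
\SU(2)\longrightarrow\Map(\CP^1,M):\quad \psi\mapsto v\circ\psi
$$
is nonzero on $H_3$.
\end{lemma}
\proof{}
Let $K$ be the component of $\Map(\CP^1,M)$ that contains $v$, and let $W=K\cup D^4$
be obtained by attaching a cell along the orbit map. Form an $S^2$-bundle $Y\to W$
from $K\times\CP^1$ and $D^4\times\CP^1$ by identifying
$(\psi,\psi z)\in\p D^4\times\CP^1$ with $(v\circ\psi,z)$. The evaluation map on the
first piece and the map $v$ on the second fit together to give a map $F:Y\to M$,
which represents $A$ on each fiber.

The bundle $Y$ is the pullback of the twistor fibration $\CP^3\to S^4$ by the map
$W\to S^4$ that collapses $K$. Hence $H^*(Y)$ is a free $H^*(W)$-module with basis
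$1,x$. Here $x$ has degree $2$ and integral $1$ over the fiber, and
$x^2=u\in H^4(W)$ is the pullback of a generator of $H^4(S^4)$.

Suppose that the orbit map vanishes on $H_3$. Then $u\ne 0$. For $a\in H^2(M)$ write
$$
F^*a=a_W+a(A)\,x,\qquad a_W\in H^2(W).
$$
Since $a^3=0$, the coefficient of $x$ in $(F^*a)^3$ vanishes. That is,
$$
3\,a(A)\,a_W^2+a(A)^3\,u=0 .
$$
Next, let $u'\in H^4(W)$ be the coefficient of $1$ in the pullback by $F$ of the
orientation class of $M$. Comparing coefficients of $1$ in $F^*(a^2)$ gives
$$
a_W^2+a(A)^2\,u=\langle a^2,[M]\rangle\,u' .
$$
Eliminating $a_W^2$, we find that
$$
{\textstyle\frac23}\,a(A)^2\,u=\langle a^2,[M]\rangle\,u'
$$
whenever $a(A)\ne 0$. Both sides are polynomial in $a$, so this holds for all $a$.
As $u\ne 0$ and $A\ne 0$, the intersection form of $M$ must be a multiple of
$a\mapsto a(A)^2$. This is impossible, since it is nondegenerate and $b_2(M)\ge 2$.
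\QED

\subsection{Proofs of the main results}\label{ss:proofs}

{\bf Proof of Theorem~\ref{thm:crit}}

Take the form $\om_0$ of \S\ref{ss:affine}. By~(\ref{eq:class}) and the hypothesis,
$(M,\om_0)$ and $X$ are symplectically aspherical. We have $b_2(M)\ge 2$ because
$[\om]^2>0$ and $[S_i]^2<0$. So $R_i\ne 0$ by Lemma~\ref{le:orbit}.

Let $e=(k_1,\dots,k_\ell)$ have $k_i\ne 0$. By Proposition~\ref{prop:moduli}, the
class $[\Mm(b_i,J)]$ is nonzero in $H_*(\Ga(P_t);\Q)$, and $c(b_i)=2-m\ne 0$.
Lemma~\ref{le:obst} shows that $P_t$ is not symplectically trivial. Thus $\ka_X$ is
injective, and by Lemma~\ref{le:ker} so is $\ka_M$. Both homomorphisms factor
through the boundary map of Moser's fibration, so their images vanish in the
homotopy groups of $\Diff$. Since $r+1=2m-4$ and $2r=4m-10$, this proves $(i)$ and
$(ii)$.
\QED

\begin{lemma}\label{le:examples}
For each $m\ge 3$ there are K\"ahler surfaces that satisfy the hypotheses of
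Theorem~\ref{thm:crit} with arbitrarily large $\ell$.
\end{lemma}
\proof{}
Let $E$ be an elliptic curve, and let $C\to E$ be the cyclic $m$-fold cover obtained
by extracting an $m$th root of a section, with $N=md$ simple zeros, of the $m$th
power of a line bundle of degree $d\ge 1$. The group $\Z/m$ acts freely on $C$ away
from $N$ fixed points, and a generator acts on the tangent lines at all of these by
the same primitive root of unity. Hence the diagonal action on $C\times C$ is free
away from $\ell=N^2$ points, at which it is scalar.

Blow up these points. The action then fixes the exceptional curves $E_i$ pointwise,
and so the quotient $M$ is a smooth projective surface. The image $S_i$ of $E_i$
pulls back to $mE_i$, and hence is a sphere of self-intersection $-m$. There is an
induced map $f:M\to E\times E$ that contracts the $S_i$.

Let $h$ be an ample class on $E\times E$. Its pullback to $C\times C$ is ample. So
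for small rational $\delta>0$ the class
$$
f^*h-\delta\sum_i\PD[S_i]
$$
pulls back to an ample class on the blow up, and is therefore ample on $M$. Let
$\om$ be a K\"ahler form in this class. Then $\om(S_i)=m\delta$, and the class
in Theorem~\ref{thm:crit} is $f^*h$. It vanishes on $\pi_2(M)$ because
$\pi_2(E\times E)=0$.
\QED

\NI
{\bf Proof of Theorem~\ref{thm:main}}

Take $m=3$ in Lemma~\ref{le:examples}, and apply Theorem~\ref{thm:crit}$(ii)$ with
$\dim T=2n-4\ge 2$.
\QED

\section{Products of surfaces}\label{se:kpi}

In this section we prove Theorem~\ref{thm:kpi}. Let $M=\Si\times\Si$, with the
product $\om$ of two equal area forms, and apply \S\ref{se:local} to the diagonal
$S$. This has genus $g$ and self-intersection $2-2g$, so that $H$ has complex
dimension
$$
d=3g-3 .
$$
Since $\pi_2(M)=0$, holomorphic spheres are no longer available, and we count curves
of genus $g$ in the fibers instead.

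\subsection{Counting curves in the fibers}\label{ss:count}

Let $Q\to S^{2d}$ be a symplectic bundle whose fiber is $M$, with a form that is
deformation equivalent to $\om$. Given a smooth family of tame almost complex
structures on the fibers, consider the space of pairs $(y,C)$, where $y\in S^{2d}$
and $C$ is an unparametrized holomorphic curve of genus $g$ and class $[S]$ in the
fiber over $y$. The complex structure on the domain is allowed to vary.

All these curves are simple, because the class $[S]$ is primitive. Their moduli
space is compact. Indeed, in a stable limit some component maps with nonzero degree
to the first factor $\Si$, and so has genus at least $g$. Since the arithmetic genus
is $g$, any other components form trees of spheres. These are constant because
$\pi_2(M)=0$, and so are excluded by stability.

The index of such a curve in a single fiber is
$$
2\bigl(c_1(S)+g-1\bigr)=2(4-4g+g-1)=-2d .
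$$
By transversality for simple curves (see~\cite{W}~\S2.1), for a generic family the
moduli space is a finite set of oriented points. The usual cobordism argument shows
that their signed number $n(Q)$ is the same for all regular families. If $Q$ is
trivial then $n(Q)=0$, since one can use a constant generic family, for which there
are no curves at all.

By Lemma~\ref{le:local} we may shrink $B$ so that, for $\al\in B$, every
$J_\al$-holomorphic curve of genus $g$ and class $[S]$ lies in the interior of $U$.

\begin{lemma}\label{le:count}
Let $F:D^{2d}\to B$ be a smooth map that has $0$ as a regular value and takes
$\p D^{2d}$ into $B^*$. Then the curves of genus $g$ and class $[S]$ for the family
$J_{F(y)}$ are the pairs $(y,S)$ with $F(y)=0$. They are regular, and up to one
global sign each counts with the sign of $\det dF(y)$.
\end{lemma}
\proof{}
Such a curve projects holomorphically to $S$ with degree one. It is therefore the
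graph of a section $\xi$ of $L$ with $\db\xi=F(y)$. A harmonic form in the image of
$\db$ vanishes, so $F(y)=0$, and then $\xi=0$. The linearization of this problem is
the normal operator
$$
(\dot y,\dot\xi)\longmapsto\db\dot\xi-dF(y)\,\dot y .
$$
The operator $\db$ is complex linear and injective, with cokernel $H$. So the
linearization is an isomorphism, and its sign is that of $\det dF(y)$.
\QED

\subsection{An application of stability}\label{ss:stab}

{\bf Proof of Theorem~\ref{thm:kpi}}

Let $\om_s=\om_{\al_0,s}$ be as in \S\ref{ss:affine}. The family
$\al\m\mapsto\om_{\al,0}$ on $B^*\simeq S^{2d-1}$ has a clutching class in
$\pi_{2d-2}(\Ham(M,\om_0))$. If this class has infinite order then $(i)$ holds.
Suppose instead that it has finite order $k\ge 1$.

Choose $F$ as in Lemma~\ref{le:count}, of degree $k$ on the boundary and radially
constant near it. By Moser's fibration there is a smooth family
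$\psi_y\in\Diff_0(M)$, $y\in S^{2d-1}$, with
$$
\psi_y^*\,\om_{F(y),0}=\om_0 .
$$
Use the $\psi_y$ to glue a second copy $D_-\times M$ to the boundary of
$D^{2d}\times M$. This gives a smooth bundle $Q\to S^{2d}$.

Over $D^{2d}$ we use the forms $\om_{F(y),s}$ and the structures $J_{F(y)}$. By
Proposition~\ref{prop:forms}, the forms tame the structures for all $s>0$. Note that
$$
\om_{F(y),s}=\om_{F(y),0}+s\be,\qquad \be=\om-\Om_0 .
$$
Over $\p D_-$ these data become the forms $\om_0+s\,\psi_y^*\be$ and the structures
$\psi_y^*J_{F(y)}$, which are $\om_0$-tame. The space of closed forms in the class
$[\be]$ is convex, and the space of $\om_0$-tame structures is contractible. We can
therefore extend $\psi_y^*\be$ over $D_-$ to a family $\be_y$ of closed forms in the
class $[\be]$, and extend $\psi_y^*J_{F(y)}$ to a family $J'_y$ of $\om_0$-tame
structures. We take both extensions to be radially constant near $\p D_-$.

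By compactness, for all sufficiently small $s>0$ the form $\om_0+s\be_y$ tames
$J'_y$ for every $y\in D_-$. For such $s$ the fibers of $Q$ carry cohomologous
symplectic forms, so that $Q$ is a symplectic bundle with fiber $(M,\om_s)$.

There are no curves in class $[S]$ over $D_-$, because $\om_0$ tames $J'_y$ and
$\om_0(S)=0$. Hence $n(Q)=\pm k$ by Lemma~\ref{le:count}. Now pull $Q$ back by a
self-map of $S^{2d}$ of degree $k'\ne 0$ for which the zeros of $F$ are regular
values. The pulled back family is again regular, and has count $\pm kk'\ne 0$. So no
nonzero multiple of $Q$ is trivial. In other words, the clutching class of $Q$ has
infinite order in
$$
\pi_{2d-1}(\Symp(M,\om_s))=\pi_{2d-1}(\Ham(M,\om_s)).
$$
Since $2d-1=6g-7$, this is $(ii)$.
\QED

\begin{rmk}\rm
The same bundles arise when $S$ is a sphere, and the argument of this subsection
again suggests an alternative between $s=0$ and $s>0$. In the situation of
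Theorem~\ref{thm:crit} we were able to work at $s=0$ because the reparametrization
group $G$ is noncompact: it is the sphere at infinity of $G/\SO(3)$ that produces
the degree in Lemma~\ref{le:degree}. A surface of higher genus has no such group of
automorphisms.
\end{rmk}

\end{document}
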